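\documentclass[11pt]{article}
\usepackage{times,amsfonts,amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\FillRad}{FillRad}

\begin{document}

\title{\textbf{Short closed geodesics in 3-manifolds with a lower Ricci curvature bound}}
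\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed 3-manifold $M$ of nonnegative Ricci curvature has a nontrivial closed geodesic of length at most $C\Vol(M)^{1/3}$, where $C$ is universal. This establishes a conjecture of Gromov for these manifolds and solves a problem left open by Liokumovich and Zhou.

The bound comes from a more general statement: if $\Ric\ge -2$ and all unit balls have sufficiently small volume, then there is a closed geodesic of length at most $1$.
\end{abstract}

\section{Introduction}

Let $M$ be a closed Riemannian $n$-manifold and let $\ell(M)$ be the length of its shortest nontrivial closed geodesic. Gromov \cite{Gr83} conjectured that $\ell(M)\le C_n\Vol(M)^{1/n}$. We prove this for 3-manifolds of nonnegative Ricci curvature.

\begin{theorem}\label{main}
There is a universal constant $C$ such that every closed Riemannian 3-manifold with $\Ric\ge0$ satisfies
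$$\ell(M)\le C\Vol(M)^{1/3}.$$
\end{theorem}

For $\Ric>0$, Liokumovich and Zhou \cite{LZ} constructed a sweepout by 1-cycles of length at most $C\Vol(M)^{1/3}$. On $S^3$ it produces a stationary geodesic net of that length, and they left open the problem of finding a closed geodesic \cite[\S6]{LZ}. Theorem \ref{main} solves this problem. In fact, neither the sign of the curvature nor the total volume is essential.

\begin{theorem}\label{local}
There is a universal $\eps>0$ with the following property. Let $M$ be a closed Riemannian 3-manifold and $r>0$. If $\Ric\ge-2/r^2$ and $\Vol B(x,r)\le\eps r^3$ for all $x\in M$, then $\ell(M)\le r$.
\end{theorem}

In particular, Gromov's inequality also holds for all closed 3-manifolds with $\Ric\ge-2$ and volume at most $\eps$, whatever their diameter. When $\Ric\ge0$ we obtain two further estimates.

\begin{corollary}\label{cor}
If $M$ is a closed 3-manifold with $\Ric\ge0$, then $\ell(M)^2\diam(M)\le C\Vol(M)$. Moreover, $\ell(M)^2\le C\Area(\Sigma)$ for every closed minimal surface $\Sigma$ in $M$.
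\end{corollary}

Let us recall what was known. Gromov's systolic inequality \cite{Gr83} proves the conjecture for essential manifolds. Croke \cite{Cr} proved it for $S^2$, and Treibergs \cite{Tr} and Croke \cite{Cr} proved it for convex hypersurfaces; see \cite{DH} for a recent account. Nabutovsky and Rotman \cite{NR04} proved the analogous bound for stationary 1-cycles in all closed manifolds. Under curvature assumptions, $\ell(M)$ was bounded in \cite{NR03, WZ}, by Rotman \cite{Ro} and Rademacher \cite{Ra} when $\Ric\ge n-1$, and by Liokumovich, Maximo and Rotman \cite{LMR} for 3-manifolds of scalar curvature at least $6$. These bounds do not improve as the volume tends to zero. To our knowledge, Theorem \ref{main} is new even for metrics of positive sectional curvature on $S^3$.

\begin{remark}
The approach suggested in \cite{LZ}, and used in \cite{LMR}, is to find a homotopically nontrivial family of short loops parametrized by $D^2$ and constant over $\partial D^2$. Theorem \ref{main} cannot be proved in this way. Berger spheres with short Hopf fibers have positive curvature and arbitrarily small volume, but every such family contains a loop of length at least $\pi$. Otherwise we could project the loops to $S^2(1/2)$ and shorten them to points, and a nonzero multiple of the Hopf map would factor through $D^2$. For sweepouts by 2-spheres the corresponding failure was found by Ambrozio and Montezuma \cite{AM}.
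\end{remark}

The idea of the proof is to use a three-dimensional family instead, with a short loop through every point of $M$. Suppose that $M$ is collapsed and has no short closed geodesic. Where $M$ looks two-dimensional, the local fundamental groups contain a distinguished element, defined up to inversion, which plays the role of a Seifert fiber. We continue it through the regions where $M$ looks one-dimensional, using curve shortening to show that it stays short. These classes are then realized by a rational 3-cycle of short loops. The obstructions coming from local $\pi_2$ and $\pi_3$ vanish after averaging a loop with its reverse. The cycle is not homologous, among short loops, to a cycle of constant loops, which is a contradiction. If the local fundamental groups are trivial, a filling argument replaces this construction.

Under a lower sectional curvature bound the topology of collapse was described by Shioya and Yamaguchi \cite{SY}; for recent work on two-dimensional Ricci limits see Bru\`e and Deng \cite{BD}. We use no fibration theorem. To control lengths we prove that a loop which is null-homotopic in a small ball can be contracted through based loops of comparable length (Theorem \ref{contraction}). The proof uses Freiman's theorem and the Steinitz lemma.

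In \S\ref{prelim} we make a topological reduction and list the results we quote. In \S\ref{two} and \S\ref{one} we study two- and one-dimensional limits. Theorem \ref{contraction} is proved in \S\ref{contract}, and the 3-cycle is built in \S\ref{families}. The results stated above are proved in \S\ref{proofs}, and \S\ref{further} contains some questions.

\section{Reduction and preliminaries}\label{prelim}

Balls are open and $C$ denotes universal constants. Spaces of loops carry the compact-open topology. We often use that $\pi_1B(x,r)$ is generated by loops at $x$ of length less than $2r$. To \emph{move} a loop along a path means to conjugate it by that path; the path is a minimizing geodesic unless we say otherwise.

\subsection{The class $\cM$.}
Let $\cM$ be the class of closed oriented Riemannian 3-manifolds with $\Ric\ge-2$ and $\ell(M)>1$ that are diffeomorphic to $S^3$ or to a connected sum of copies of $S^2\times S^1$. It is preserved by scaling up the metric. For $M\in\cM$, Birkhoff curve shortening \cite{Kl} gives:

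\begin{itemize}
\item[(H)] For $\rho\le1$, every compact family of closed curves of length $\le\rho$ is homotopic, through curves of length $\le\rho$, to a family of constant curves.
\end{itemize}

Hence a ball of radius $1/2$ lifts to the universal cover of $M$, which is an open subset of $S^3$. So such a ball embeds in $S^3$, and its connected open subsets have torsion-free fundamental groups. For this and other classical facts about 3-manifolds see \cite{He}.

The Rips complex of $M$ at scale $\eta$ has as simplices the ordered tuples of points of diameter $\le\eta$. If the filling radius satisfies $\FillRad(M)<\eta/2$, then the fundamental cycle of a fine triangulation of $M$ bounds in this complex.

\begin{lemma}\label{reduction}
If Theorem \ref{local} is false, there are $M_i\in\cM$ with $\sup_x\Vol B(x,1)\to0$ and $\FillRad(M_i)\to0$.
\end{lemma}

\begin{proof}
Take counterexamples with $\eps\to0$, scale them so that $r=1$, and pass to oriented covers. Guth \cite[Theorem 1]{Gu} proved that a 3-manifold of filling radius at least $R$ contains an $R$-ball of volume at least $R^3/C$. So $\FillRad(M_i)\to0$. An essential manifold has a noncontractible loop of length at most $6\FillRad$ \cite{Gr83}, so $M_i$ is inessential for large $i$. It therefore has no prime summand that is aspherical or has nontrivial finite fundamental group. By the Poincar\'e conjecture, $M_i\in\cM$.
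\end{proof}

\subsection{Sequences.}
Fix a nonprincipal ultrafilter on $\mathbb N$. All limits are taken along it, and \emph{most $i$} means all $i$ in some set of the ultrafilter. A sequence $(M_i,x_i)$ in $\cM$ then has a pointed Gromov--Hausdorff limit $X$. For $z\in X$ we write $z_i$ for points converging to $z$. A sequence of loops is \emph{tiny} if the lengths tend to $0$. Uniform constants come from the following diagonal principle.

\begin{itemize}
\item[(D)] Let $P_1\Rightarrow P_2\Rightarrow\cdots$ be properties of elements of sets $A_i$. Suppose that for each sequence $a_i\in A_i$ there is $T$ such that $a_i$ has $P_T$ for most $i$. Then there is $T$ such that, for most $i$, all elements of $A_i$ have $P_T$.
\end{itemize}

To see this, choose $a_i$ violating $P_T$ with $T\le i$ as large as possible.

\subsection{Ricci curvature.}
We use the following results.

\begin{itemize}
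\item[(R1)] \emph{Packing.} Let $B(z,\de)\subset U\subset M\in\cM$ and $0<2\eta\le\de\le1$. Let $S_\eta\subset\pi_1(U,z)$ be the set of classes of loops of length $\le\eta$. Every subset $S$ of $S_{\de/2}$ is covered by at most $C(\de/\eta)^3$ sets $gS_\eta$ with $g\in S$. This is the Bishop--Gromov inequality in the universal cover of $U$.

\item[(R2)] \emph{Margulis lemma} \cite[Theorem 1]{KW}. There are universal $\eps_0\in(0,1/10)$ and $k\in\mathbb N$ such that for $M\in\cM$ and $\de\le1$, the image of $\pi_1B(z,\eps_0\de)$ in $\pi_1B(z,\de)$ has a normal nilpotent subgroup of index dividing $k$.

\item[(R3)] \emph{Splitting} \cite{CC96}. Let $Y$ be a limit of relatively compact balls in 3-manifolds, with radii tending to infinity and $\Ric\ge-o(1)$. Every line in $Y$ splits off isometrically, and if $\R^3$ splits off then $Y=\R^3$. Suppose that $Y$ is a limit of regular covers and that the bases converge to $\R^d$. The deck groups converge to a closed group $G$ of isometries with $Y/G=\R^d$ \cite{FY}. Lifting lines, we get $Y=\R^d\times Z$, where $G$ acts trivially on $\R^d$ and transitively on $Z$.

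\item[(R4)] \emph{Volume convergence} \cite{Co}. A ball in a 3-manifold of almost nonnegative Ricci curvature is Gromov--Hausdorff close to the Euclidean 3-ball of the same radius if and only if its volume is almost Euclidean.

\item[(R5)] \emph{Regular points.} Suppose that $X$ is not a point. By Colding and Naber \cite[Theorems 1.18, 1.20]{CN} there is $d=\dim X\in\{1,2,3\}$ such that almost every point is regular, meaning that all its tangent cones are $\R^d$. Almost every pair of points is joined by a minimizing geodesic of regular points. So there is a countable dense set $\mathcal D\subset X$ in which every pair is joined in this way. We have $d\le2$ exactly when $\Vol B(x_i,1)\to0$ \cite{CC97}. If $d=1$, then $X$ is a line, a ray, a segment or a circle \cite{Ch, KL}.
\end{itemize}

\section{Short loops near regular points}\label{two}

In this section $X$ is a limit of manifolds in $\cM$, of dimension $d\in\{2,3\}$. A universal constant $\theta<1/100$ will be fixed in the next proof. Call $B(z,r)\subset X$ \emph{flat} if $r/\theta\le1/10$ and $B(z,r/\theta)$ is at pointed Gromov--Hausdorff distance less than $\theta r$ from the ball of the same radius in $\R^d$. All sufficiently small balls centered at a regular point are flat.

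\begin{lemma}\label{flat}
Let $B(z,r)$ be flat and $U_i=B(z_i,r/\theta)$. For most $i$, the loops of length $\le10r$ at $z_i$ generate a cyclic subgroup $\langle v_i\rangle$ of $\pi_1U_i$, which is trivial if $d=3$. If $v_i\ne1$ for most $i$, there are integers $N_i\to\infty$ such that:
\begin{itemize}
\item[(a)] for $|m|\le N_i$ the class $v_i^m$ contains a loop of length $\le2r$, and every loop of length $\le10r$ at $z_i$ represents some $v_i^m$ with $|m|\le11N_i$;
\item[(b)] for every $w\in B(z,r)$, the classes $v_i$ moved to $w_i$ are represented by tiny loops.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Let $H\subset\pi_1U$ be the subgroup in question. It acts on the universal cover $(\tilde U,\tilde z)$, and we put $|a|=\operatorname{dist}(a\tilde z,\tilde z)$.

\textbf{Step 1.} Fix $\eps>0$. We claim that if $\theta$ is small and $H\neq1$, then $d=2$, the ball $B(\tilde z,10)$ is $\eps$-close to a Euclidean 3-ball, $H=\langle v\rangle$, and there is $N\in\mathbb N$ such that
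\begin{equation}\label{transl}
\begin{gathered}
v^m\text{ moves points of }B(\tilde z,5)\text{ by at most }|m|/N+\eps\text{ if }|m|\le N,\\
|v^m|\le10\ \Longrightarrow\ |m|\le11N.
\end{gathered}
\end{equation}
It suffices to check this along a sequence of balls $U$ with $\theta\to0$. By (R3) the covers converge to $\R^d\times Z$ with $Z$ homogeneous. If $Z$ is compact, then eventually no element has $\diam Z+1\le|a|\le\diam Z+20$. Since $H$ is generated by elements with $|a|\le10$, it is then finite, hence trivial. Otherwise $Z$ contains a line. Then $d=2$, $Z=\R$, and the limit group contains all translations of $Z$.

So there are elements $g\ne1$ of $H$ converging to the identity. They have infinite order. Let $n$ be the first exponent with $|g^n|\ge1$; then $n\to\infty$. If $m/n\to t$, the limit of $g^m$ is a square of an isometry of $Z$, hence a translation. The amount of translation is additive in $m$, is bounded for $|m|\le n$, and equals $\pm1$ for $m=n$. With a suitable orientation of $Z$ it therefore equals $t$.

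Let $F=\{a\in H:|a|\le1\}$, a finite set. Eventually every $a\in H$ with $|a|\le11$ can be written as $g^ma'$ with $a'\in F$ and $|m|\le(|a|+1)n$. Induction on word length gives $H=\langle g\rangle F$. Thus $H$ is torsion-free and virtually cyclic, so $H=\langle v\rangle$. Let $h:H\to\R$ be the homomorphism with $h(g)=1/n$, and let $N=1/|h(v)|$. Writing $a^2=g^ma'$ for $a\in F$, we get $2\max_F|h|\le3+\max_F|h|$. So $|h|\le3$ on $F$.

If $a'$ converges to the identity, each fixed power of it eventually lies in $F$, and so $h(a')\to0$. It follows that a sequence $a\in H$ has $|a|$ bounded if and only if $h(a)$ is bounded, and that it then converges to the translation by $\lim h(a)$. (The limit is not a reflection, because $H$ is abelian.) This proves the claim.

\textbf{Step 2.} Now fix $\theta$ and consider the sequence $U_i$, with $v_i\neq1$. By (R4) the volume of $B(\tilde z_i,1)$ is bounded below. By \eqref{transl} the projection of this ball to $M_i$ is at most $(22N_i+1)$-to-one. Since $d=2$, the volume of the image tends to zero. Hence $N_i\to\infty$, and (a) holds.

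For (b) we use the argument of Cheeger and Colding \cite{CC97} that excludes small subgroups. Let $u$ be the limit of $v_i$ on the limit of the balls $B(\tilde z_i,5)$. By \eqref{transl}, all powers of $u$ move points by at most $\eps$. Suppose that $u$ moves a point $\tilde w\in B(\tilde z,1)$, and put
$$\Delta(s)=s^{-1}\sup\{\operatorname{dist}(u^mp,p):m\in\Z,\ p\in B(\tilde w,s)\}.$$
Then $\Delta(1)\le\eps$, $\Delta(s/2)\le2\Delta(s)$, and $\Delta(s)\to\infty$ as $s\to0$. So $1/20\le\Delta(s)\le1/10$ for some $s\le1$. By (R4) and the Bishop--Gromov inequality, $s^{-1}B(\tilde w,3s)$ tends to a Euclidean ball as $\eps,\theta\to0$. If this situation occurred for arbitrarily small $\eps$, we would obtain a nontrivial group of isometries of $\R^3$ moving all points of the unit ball by at most $1/10$. There is no such group. So $u$ fixes $B(\tilde z,1)$ when $\eps$ is a small universal constant, and this determines $\theta$.
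\end{proof}

From now on $d=2$, and we often omit the index $i$. We call $v$ the \emph{fiber} of the flat ball.

\begin{lemma}\label{normal}
Let $B(z,r)$ be flat with fiber $v$, and let $r/\theta\le\de\le1/2$. For most $i$ the following hold in $\pi_1B(z_i,\de)$.
\begin{itemize}
\item[(a)] A tiny loop based within $\de/5$ of $z_i$, moved to $z_i$, has a positive power in $\langle v\rangle$.
\item[(b)] If $g$ is a loop at $z_i$ of length less than $\eps_0\de$, then $gv^kg^{-1}=v^{\pm k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Any fixed number of powers of the loop in (a) belong to $S_{\de/2}$. By (R1), two of them lie in the same translate of $S_r\subset\langle v\rangle$. This proves (a). The same argument applied to $gvg^{-1}$ gives $gv^pg^{-1}=v^q$ with $p>0$. We may assume $v\neq1$. By (R2), $u=v^k$, $gug^{-1}$ and $g^k$ lie in a torsion-free nilpotent group. In it $u^{p^k}$ and $u^{q^k}$ are conjugate, so $q=\pm p$. Roots in such a group are unique, so $gug^{-1}=u^{\pm1}$.
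\end{proof}

Suppose that two flat balls, with fibers $v,v'$, contain a common point $w$. By Lemma \ref{flat}(b) both fibers are represented by tiny loops at $w_i$, so each is a power of the other in $\pi_1(U_i\cup U_i',w_i)$. This group is torsion-free. Hence
\begin{equation}\label{overlap}
v'=v^{\pm1}\quad\text{in }\pi_1(U_i\cup U_i',w_i).
\end{equation}
A geodesic of regular points can be covered by finitely many arbitrarily small flat balls, with centers in order along it and including its ends, so that consecutive balls meet on the geodesic. Applying \eqref{overlap} repeatedly identifies the first and last fibers, up to inversion, along a path in $M_i$ of almost the same length as the geodesic. We call this path a \emph{regular path}.

\begin{proposition}\label{consistent}
Let $\la\le\eps_0/200$. Let $B(z,r)$ and $B(z',r')$ be flat, with $r,r'\le\theta\la$ and fibers $v,v'$. If $v'$ is moved to $z_i$ along any path of length $\le10\la$, then $(v')^k=v^{\pm k}$ in $\pi_1B(z_i,100\la/\eps_0)$ for most $i$.
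\end{proposition}

\begin{proof}
Choose a point of $\mathcal D$ in each ball and join them by a regular path. This gives $v'=v^{\pm1}$ along some path of length $\le11\la$. The two paths differ by a loop of length $\le21\la$, to which Lemma \ref{normal}(b) applies.
\end{proof}

\section{One-dimensional limits}\label{one}

Now let $\dim X=1$. We work over a minimizing segment of $X$, or over all of $X$ if it is not a circle. Choose minimizing geodesics in $M_i$ converging to it and call them the \emph{axis}. The corresponding part of $M_i$ lies within $o(1)$ of the axis. In this section loops are moved along the axis.

\begin{lemma}\label{transport}
Let $I$ be a compact segment containing no endpoint of $X$, let $z\in I$, and let $\de>0$. For all sufficiently small $r$ there is $n$ such that the following holds for most $i$. Every loop of length $\le r/10$ based on the axis over $I$ can be turned into a product of at most $n$ loops of length $\le r/10$ based on the axis within $2r$ of $z_i$. Apart from inserting backtracks, this uses at most $n$ relations. Each relation is a loop of length $\le3r$, based on the axis over $I$ and null-homotopic in the $\de$-ball about its base point.
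\end{lemma}

\begin{proof}
We claim that a loop of length $\le r/10$ at an axis point $y$, moved a distance $r$, is homotopic in $B(y,\de)$ to a loop of length $\le r/5$. If not, take $r\to0$ and indices $i$ for which $(r^{-1}M_i,y)$ converges to $\R$. By (R3), the rescaled universal covers of $B(y,\de)$ converge to $\R\times Z$, and limits of deck transformations act trivially on $\R$. The lifted axis converges into $\R\times\{\mathrm{pt}\}$, along which displacement is constant. This is a contradiction.

A loop of length $\le r/5$ can be cut into ten arcs, and these can be closed up along the axis to form loops of length $\le r/10$. Their base points are within $r/10+o(1)$ of the old one. Now alternately move loops towards $z_i$ and cut them.
\end{proof}

A \emph{section} at an interior point $y\in X$ is a sequence of closed connected embedded surfaces that converge to $y$ and have odd intersection number with the axis. Since small balls embed in $S^3$, a section separates the two sides of $y$ locally.

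\begin{proposition}\label{necks}
Either every interior point of $X$ has a section by spheres, or none does and every interior point has a section by tori. Let $J\subset X$ be a segment of length $\le1/4$ containing at most one endpoint of $X$. For most $i$, such sections at the other ends of $J$ cut out a compact submanifold converging to $J$. It is $S^2\times[0,1]$ or a ball in the first case, and $T^2\times[0,1]$ or a solid torus in the second.
\end{proposition}

\begin{proof}
For a segment $I$ in the interior of $X$, let $W_I$ be the $\eps_i$-neighborhood of the axis over $I$. Here $\eps_i\to0$ slowly, so that $W_I$ contains all points converging to the interior of $I$. The group $\pi_1W_I$ is generated by tiny loops on the axis. By Lemma \ref{transport}, for nondegenerate segments $I'\subset I\subset\operatorname{int}I''$,
\begin{equation}\label{sameimage}
\pi_1W_{I'}\text{ and }\pi_1W_I\text{ have the same image in }\pi_1W_{I''}.
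\end{equation}

\textbf{Step 1.} Let $y$ be an interior point and $\de$ small. A regular level of a smoothed distance function gives closed surfaces that converge to $y$ and have intersection number one with the axis. Take a compact submanifold between $B(y_i,\de)$ and $B(y_i,2\de)$. By (R2), each component of the surface has amenable $\pi_1$-image there, so its homology class has zero simplicial norm \cite{Gr82}. By Gabai's theorem \cite[Corollary 6.18]{Ga} the Thurston norm is half the simplicial norm. So the class is represented by embedded spheres and tori, one of which has odd intersection number with the axis. Letting $\de\to0$ slowly, we obtain a section by spheres or by tori.

\textbf{Step 2.} The set $S$ of points with a section by spheres is closed in the interior of $X$. Let $y\notin S$. If $I''$ is a small segment around $y$, then sections by tori over its interior are incompressible in $W_{I''}$, since a compression would produce a sphere. Let $\Sigma_1,\Sigma_2$ be such sections at distinct interior points of a segment $I\subset\operatorname{int}I''$.

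The torus $\Sigma_1$ splits $\pi_1W_{I''}$ as an amalgamated product. By \eqref{sameimage}, the image of $\pi_1W_I$ lies in both factors, so it equals $\pi_1\Sigma_1$. The region $R$ between $\Sigma_1$ and $\Sigma_2$ is $\pi_1$-injective in $W_{I''}$ and lies in $W_I$. Hence $\pi_1\Sigma_1\to\pi_1R$ is an isomorphism, and $R\subset S^3$ is $T^2\times[0,1]$. By subdivision, the same holds over any segment disjoint from $S$.

\textbf{Step 3.} Suppose that $S$ is neither empty nor the whole interior. Orienting $X$ suitably, we find nearby points $y_{-1}<y_0<y_1<y_2$ with $y_0\in S$ and $(y_0,y_2]\cap S=\emptyset$. Choose sections $\Sigma_j$ at $y_j$, with $\Sigma_0$ a sphere, and let $R_{jl}$ be the region between $\Sigma_j$ and $\Sigma_l$. By duality some loop in the torus $\Sigma_1$ is nonzero in $H_1(R_{01};\Q)=H_1(R_{02};\Q)$. By \eqref{sameimage} it is homotopic in $R_{-1,2}$ to a loop in $R_{-1,0}$. This is impossible, since $H_1(R_{-1,2})=H_1(R_{-1,0})\oplus H_1(R_{02})$.

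\textbf{Step 4.} If the sections are spheres, the proposition follows from Alexander's theorem. Suppose they are tori and $e$ is an endpoint of $X$. The region $R$ cut off by a section near $e$ lies in $S^3$, so it is a solid torus or the exterior of a nontrivial knot. Moving the section changes $R$ only by a collar. So the isomorphism between the fundamental groups of two such regions can be made to factor through $\pi_1B(e_i,\eps_0\de)\to\pi_1B(e_i,\de)$. By (R2), $\pi_1R$ is virtually nilpotent, and $R$ is a solid torus.
\end{proof}

\section{Contracting loops through short loops}\label{contract}

\begin{theorem}\label{contraction}
There are universal $C_1$ and $r_0>0$ with the following property. Let $M\in\cM$ and $r\le r_0$. A loop at $x$ of length $\le r$ that is null-homotopic in $B(x,r)$ can be contracted through loops based at $x$ of length $\le C_1r$.
\end{theorem}

This does not follow directly from (H), because curve shortening may carry a loop far away. We reduce the problem at scale $r$ to the problem at scale $r/2$, as is done for filling functions of groups (compare \cite{Pa}).

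Rescale so that $r=1$. Call a loop \emph{elementary} if it has length $\le1/2$ and is null-homotopic in the ball of radius $1/2$ about its base point. Two loops at $x$ are \emph{$T$-equivalent} if they are related by based homotopies and by insertions and deletions of elementary loops, with all lengths at most $T$. The number of steps is not restricted.

It suffices to find $T$ and $r_0$ such that every loop as in the theorem is $T$-equivalent to the constant loop. Indeed, let $S(r)$ be the optimal length bound at scale $r$ in a given $M$. Then $S(r)\le Tr+S(r/2)$, and $S(r)\to0$ as $r\to0$. Hence $S(r)\le2Tr$.

If there are no such $T$ and $r_0$, rescaling gives $(M_i,x_i)$ in $\cM$ with $\ell(M_i)\to\infty$, and loops $\ga_i$ of length $\le1$ that are null-homotopic in $B(x_i,1)$ but not $i$-equivalent to the constant loop. Let $\Pi$ be the group of sequences of loops at $x_i$ of bounded length, where two sequences are identified if for some $T$ they are $T$-equivalent for most $i$. Then $[\ga_i]\ne1$ in $\Pi$. The next two lemmas contradict this.

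A \emph{progression} in $\Pi$ consists of an integer $q\ge0$, norms $\|\cdot\|_i$ on $\R^q$, and maps $\varphi_i$ from $\Z^q$ to loops at $x_i$, such that $\varphi(m)=[\varphi_i(m_i)]$ defines a homomorphism
$$\varphi:\cV=\{(m_i):m_i\in\Z^q,\ \|m_i\|_i\text{ bounded}\}\longrightarrow\Pi.$$

\begin{lemma}\label{progression}
There is a progression such that:
\begin{itemize}
\item[(i)] for each $g\in\Pi$ there is $\chi(g)=\pm1$ with $g\varphi(m)g^{-1}=\varphi(\chi(g)m)$ for all $m\in\cV$;
\item[(ii)] the sequences of loops of length $\le3$ lie in finitely many cosets of $A=\varphi(\cV)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X$ be the limit. Loops at other points are moved to $x_i$ along paths of bounded length. Given (i), the subgroup $A$ is normal, and (ii) follows from:
\begin{itemize}
\item[(ii$'$)] for each $z$ in a dense subset of $X$ there is $\eta>0$ such that the loops of length $\le\eta$ at $z_i$ lie in finitely many cosets of $A$.
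\end{itemize}
Indeed, (R1) with $\de=1/10$ extends (ii$'$) to loops of length $\le1/20$, the relations used being elementary. Take a finite $10^{-3}$-net of such points in $B(x,3)$ and fix minimizing geodesics between them. A loop of length $\le3$ is then a product of boundedly many of these geodesics and of loops of length $\le1/20$ at net points.

\textbf{Case 1: $X$ is a point or $\dim X=3$.} Take $q=0$. If $X$ is a point, then $M_i=B(x_i,1/2)$, and loops of length $\le1/2$ are elementary by (H). If $\dim X=3$, sufficiently short loops at a regular point are elementary by Lemma \ref{flat}.

\textbf{Case 2: $\dim X=2$.} Consider a flat ball $B(z,r)$ with fiber $v\ne1$. Put $q=1$ and $\|m\|_i=|m|/N_i$. For $0\le m\le N_i$ let $\varphi_i(m)$ be a shortest loop representing $v_i^m$, and extend by
\begin{equation}\label{division}
\varphi_i(pN_i+m)=\varphi_i(N_i)^p\varphi_i(m),\qquad p\in\Z,\quad 0\le m<N_i.
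\end{equation}
Since $r<10^{-3}$, every relation of length $\le100r$ in $\pi_1U_i$ is elementary. By Lemma \ref{flat}(a), $\varphi$ is a progression based at $z_i$, and its image contains all loops of length $\le r$. If $v=1$, these loops are elementary and we take $\varphi$ trivial.

Let $B(z',r')$ be a second flat ball, with progression $\varphi'$, meeting the first at $w$. If the fibers are trivial in $\pi_1(U_i\cup U_i')$, then $\varphi$ and $\varphi'$ are both trivial. Otherwise the fibers have infinite order there. By (R1), at least $cN_i$ distinct powers of $v_i$ are represented by loops of length $\le\min(r,r')$ at $w_i$, with $c>0$ independent of $i$. These loops are also distinct in $\pi_1U'_i$, so $cN_i\le22N_i'+1$. By symmetry, the two balls define the same group $\cV$. By \eqref{overlap} we have $\varphi(m)=\varphi'(\pm m)$ whenever $|m_i|\le\min(N_i,N_i')$, and such $m$ generate $\cV$. Thus moving along a regular path carries one progression to the other, up to sign.

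Choose a flat ball at each point of $\mathcal D$, and use one of these points as the base point. Every element of $\Pi$ is a finite product of regular paths between points of $\mathcal D$ and of loops $g$ of length less than $\eps_0/10$ at such points. Lemma \ref{normal}(b) with $\de=1/10$ gives elementary relations $g\varphi(km)g^{-1}=\varphi(\pm km)$ for $|km_i|\le N_i$. These $m$ generate $\cV$, since $N_i\to\infty$. So the progression $m\mapsto\varphi(km)$ satisfies (i). Its image has finite index in that of $\varphi$, so it satisfies (ii$'$).

\textbf{Case 3: $\dim X=1$.} Here $X$ is not a circle, since otherwise $M_i$ would contain noncontractible loops of bounded length. We move loops along an axis converging to all of $X$. By Proposition \ref{necks}, each $z\in X$ has $\eta\in(0,1/4)$ and neighborhoods $B(z_i,\eta)\subset W_i\subset B(z_i,1/2)$ with $\pi_1W_i$ free abelian. So sufficiently short loops at any given point commute in $\Pi$.

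By Lemma \ref{transport}, the subgroup $\Pi_0$ generated by sufficiently short loops at an interior point depends neither on the point nor on the length bound. It is abelian. Taking the point near an endpoint of $X$, we see that $\Pi_0$ commutes with short loops at that endpoint. These loops and $\Pi_0$ generate $\Pi$. So $\Pi_0$ is central.

Fix an interior point $z$, with $\eta$ small, and let $P\subset\pi_1W_i$ be the set of classes of loops of length $\le\eta/100$ at $z_i$. We use additive notation, with $nP=P+\dots+P$. By (R1), $|5P|\le C|P|$. By Ruzsa's form of Freiman's theorem (see \cite{GR}), $4P$ contains a set
$$Q=\{m_1g_1+\dots+m_qg_q:|m_a|\le N_a\}$$
with $q\le C$, integers $N_a\ge1$, and $|Q|\ge|P|/C$. A maximal disjoint family of sets $p+Q\subset5P$ with $p\in P$ has boundedly many members. So boundedly many sets $p+2Q$ cover $P$.

The number $q$ is the same for most $i$. Put $\|m\|_i=\max|m_a|/N_a$, and let $\varphi_i(m)$ be the product of loops representing the $m_ag_a$, each defined as in \eqref{division}. Relations $a+b=c$ between shortest representatives of elements of $20P$ are elementary. Hence $\varphi$ is a progression with image in $\Pi_0$, and the loops defining $P$ lie in finitely many cosets of it. Condition (i) holds with $\chi=1$. Lemma \ref{transport} gives (ii$'$) at every interior point.
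\end{proof}

\begin{lemma}
We have $[\ga_i]=1$ in $\Pi$.
\end{lemma}

\begin{proof}
We may assume that $\chi$ is a homomorphism trivial on $A$. This is automatic unless every element of $A$ has order at most $2$, and in that case we take $\chi=1$. Let $s_1=1,s_2,\dots,s_n$ represent the distinct cosets in (ii). Call $(a,b,c)$ \emph{admissible} if $s_as_b\in As_c$. In that case fix $m_{abc}\in\cV$ with $s_as_b=\varphi(m_{abc})s_c$.

Let $F$ be the free abelian group on symbols $z_{abc}$, one for each admissible triple. Let $\Gamma$ be generated by $F$ and $\sigma_1,\dots,\sigma_n$, with relations
$$\sigma_1=1,\qquad\sigma_af\sigma_a^{-1}=f^{\chi(s_a)}\quad(f\in F),\qquad\sigma_a\sigma_b=z_{abc}\sigma_c.$$
This group does not depend on $i$, and it maps to $\Pi$ by $\sigma_a\mapsto s_a$, $z_{abc}\mapsto\varphi(m_{abc})$. Define $\mu=(\mu_i):F\to\cV$ by $z_{abc}\mapsto m_{abc}$. The kernel $F_0$ of $F\to\Gamma$ is finitely generated, and $\varphi(\mu(F_0))=1$.

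By (ii) and (D) there is $T_1$ such that, for most $i$, every loop $\alpha$ at $x_i$ of length $\le3$ is $T_1$-equivalent to $\varphi_i(m(\alpha))s_{a(\alpha)}$ with $\|m(\alpha)\|_i\le T_1$. Fix such $m(\alpha)$ and $a(\alpha)$. Call three such loops $\alpha,\beta,\omega$ a \emph{triangle} if $\alpha\beta$ is homotopic to $\omega$ through based loops of length $\le6$. Call $m\in\Z^q$ \emph{$T$-trivial} if $\|m\|_i\le T$ and $\varphi_i(m)$ is $T$-equivalent to the constant loop. By (D) there is $T_2\ge T_1$ such that for most $i$:
\begin{itemize}
\item for every triangle, $(a,b,c)=(a(\alpha),a(\beta),a(\omega))$ is admissible, and the vector $m(\alpha)+\chi(s_a)m(\beta)+\mu_i(z_{abc})-m(\omega)$ is $T_2$-trivial;
\item $\mu_i$ maps a fixed finite generating set of $F_0$ to $T_2$-trivial vectors.
\end{itemize}
Let $K_i\subset\Z^q$ be generated by the $T_2$-trivial vectors. Let $\Gamma$ act on $\Z^q/K_i$ through $\chi$, and put
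$$\Gamma_i=\big((\Z^q/K_i)\rtimes\Gamma\big)\big/\{(\mu_i(f),f^{-1}):f\in F\}.$$
The subgroup divided out is normal. Since $\mu_i(F_0)\subset K_i$, the group $\Z^q/K_i$ embeds in $\Gamma_i$. The map $\alpha\mapsto(m(\alpha),\sigma_{a(\alpha)})\in\Gamma_i$ is multiplicative on triangles.

Triangulate a null-homotopy of $\ga_i$ in $B(x_i,1)$ finely. Join $x_i$ to the interior vertices by minimizing geodesics, and to the boundary vertices by initial arcs of $\ga_i$. Edges give loops of length $\le3$ and faces give triangles. It follows that $\ga_i$ maps to $1\in\Gamma_i$. Hence $\sigma_{a(\ga_i)}$ lies in the image of $F$, so $s_{a(\ga_i)}\in A$ and $a(\ga_i)=1$. Therefore $m(\ga_i)\in K_i$.

So $m(\ga_i)$ is a signed sum of $T_2$-trivial vectors. We have no bound on the number of terms. However, by the Steinitz lemma for arbitrary norms \cite{GS}, the terms can be ordered so that all partial sums have norm at most $2qT_2$. By (D), $\varphi_i(m\pm m')$ is $T_3$-equivalent to $\varphi_i(m)\varphi_i(m')^{\pm1}$ for all $m,m'$ of norm at most $2qT_2$, with $T_3$ independent of $i$. Removing the terms one at a time, we see that $\varphi_i(m(\ga_i))$, and hence $\ga_i$, is $T$-equivalent to the constant loop with $T$ independent of $i$.
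\end{proof}

This proves Theorem \ref{contraction}.

\section{Families of short loops}\label{families}

Throughout this section $M\in\cM$. A continuous loop $\ga$ is \emph{$R$-small} if it lies in $B(\ga(0),R)$ and its lift to the universal cover of this ball stays at distance less than $R$ from its initial point. Such a loop may be very long. We shorten families of them by the method of Nabutovsky and Rotman \cite{NR13}; compare the notion of $L$-shortness in \cite{LMR}.

\begin{lemma}\label{shorten}
Let $R\le r_0/3$. A family of $R$-small loops $\ga_z$, parametrized by a compact polyhedron of dimension $\le3$, is homotopic to a family of loops of length $\le CR$. The homotopy fixes base points and increases lengths by at most $CR$.
\end{lemma}

\begin{proof}
Consider one loop $\ga$. Divide it into very small arcs lying in convex balls. Join $\ga(0)$ to each division point by a path of length less than $R$ that is homotopic in $B(\ga(0),R)$ to the initial arc of $\ga$. Two consecutive paths and the short geodesic between their ends form a loop to which Theorem \ref{contraction} applies with $r=3R$. Concatenating the resulting homotopies, we obtain a continuous family of paths $\tau(s)$ of length $\le CR$ from a fixed point to $\ga(s)$. Appending short geodesics gives such paths for all nearby loops $\ga_z$, continuously in $z$.

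Take a partition of unity $t_1,\dots,t_n$ on the polyhedron, with at most four functions nonzero at any point, such that paths $\tau_j(z,s)$ of this kind exist on the support of $t_j$. Put $u_j=\min(1,8t_j)$. Define $0=s_0\le\dots\le s_n=1$ by making $s_j-s_{j-1}$ proportional to $\max(t_j-1/8,0)$. Then $u_j=1$ or $s_{j-1}=s_j$. Let $\hat\tau_j(s)$ be the restriction of the path $\tau_j(z,s)$ to $[1-u_j,1]$.

First grow the backtrack $\hat\tau_j(s_j)^{-1}\hat\tau_j(s_j)$ at each point $\ga_z(s_j)$. Then deform the $j$-th block of the loop through the paths
$$\ga_z|_{[s_{j-1},s]}\cdot\hat\tau_j(s)^{-1}\cdot\hat\tau_j(s_j),$$
with $s$ decreasing from $s_j$ to $s_{j-1}$. If the $j$-th block is given a parameter interval of length $t_j$, everything is continuous in $z$. At most eight paths $\hat\tau_j$ are added, and at the end only they remain.
\end{proof}

Let $\Omega_x^\rho$ be the space of loops at $x$ of length $\le\rho$. Reversal of loops is an involution of it. In the rest of this section homology has rational coefficients.

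\begin{lemma}\label{vanishing}
There is a universal $C_2$ such that if $C_2\rho\le\min(1,\diam M)$ and $j\in\{1,2\}$, then every reversal-invariant class in $H_j(\Omega_x^\rho)$ vanishes in $H_j(\Omega_x^{C_2\rho})$.
\end{lemma}

\begin{proof}
Let $K$ be a large universal constant and $R_l=K^l\rho$ for $1\le l\le10$. Let $Y_l$ be the universal cover of $B(x,R_l)$, and let $V_l=B(\tilde x,R_l/2)\subset Y_l$. There are natural maps $V_l\to V_{l+1}$. By Theorem \ref{contraction} they are trivial on $\pi_1$ if $K>C_1$.

\textbf{Step 1.} We claim that $V_l\to V_{l+1}$ has rank at most one on $H_2$, and rank zero if some loop in $\Omega_x^\rho$ is nontrivial in $B(x,R_{l+1})$.

The map factors through a compact connected submanifold $Q$ with $B(\tilde x,R_l/2)\subset Q\subset B(\tilde x,R_l)\subset Y_{l+1}$. Since $Y_{l+1}$ is simply connected, closed surfaces in it separate. So $H_2(Q)$ is spanned by the components of $\partial Q$, whose sum is zero, and these correspond bijectively to the components of $Y_{l+1}\setminus Q$. Call such a component \emph{deep} if it is not contained in $V_{l+1}$. The boundaries of the other components vanish in $H_2(V_{l+1})$. It suffices to show that there are at most two deep components, and at most one under the extra assumption.

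Suppose there are at least two for a sequence with $K\to\infty$. Divide distances by $\sqrt KR_l$ and pass to a limit of the covers. Then $Q$ shrinks to a cut point, and rays in different deep components form lines. By (R3) the limit is $\R$. This excludes three deep components. A nontrivial loop gives a deck transformation of infinite order, whose orbit is unbounded and has steps of length $o(1)$. The limit group is then transitive on $\R$. So no point of $M$ is at distance $\sqrt KR_l$ from $x$, contrary to the assumption on the diameter.

\textbf{Step 2.} Attaching 2-cells, we factor $V_l\to V_{l+1}$ through a simply connected space $A_l$. The map $A_l\to A_{l+2}$ factors through $V_{l+1}\to V_{l+2}$. So it has rank at most one on $H_2$. It vanishes on $H_3$, because $V_{l+1}$ is an open 3-manifold.

For a simply connected space $A$, the algebra $H_*(\Omega A)$ is the enveloping algebra of $\pi_*(\Omega A)\otimes\Q$, and reversal induces its antipode \cite{MM}. Thus, naturally in $A$,
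$$H_1(\Omega A)=\pi_2A\otimes\Q,\qquad H_2(\Omega A)=(\pi_3A\otimes\Q)\oplus\textstyle\bigwedge^2(\pi_2A\otimes\Q).$$
Reversal acts by $-1$ on $\pi_2A\otimes\Q$ and $\pi_3A\otimes\Q$. It acts by $+1$ on the last summand, which is spanned by the elements $ab-ba$.

Split $\Omega_x^\rho$ into the loops that are trivial in $B(x,R_7)$ and the rest. Both parts are open and invariant under reversal. Loops of the first part lift to loops in $V_7$. A linear map of rank at most one vanishes on $\bigwedge^2$. So invariant classes die under $\Omega A_7\to\Omega A_9$, and hence in $\Omega V_{10}$.

If the second part is nonempty, Step 1 shows that $A_1\to A_3$ and $A_3\to A_5$ vanish on $H_2$. The kernel of $\pi_3\otimes\Q\to H_3$ is spanned by Whitehead products, so $A_1\to A_5$ vanishes on both $\pi_2\otimes\Q$ and $\pi_3\otimes\Q$. Loops of the second part lift to paths in $V_1$ with locally constant endpoint. In $A_l$, a space of paths with fixed ends is homotopy equivalent to the loop space. Hence all classes of degree $1$ or $2$ die in spaces of paths in $V_6$.

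In both cases the given class bounds a chain of $R_{10}$-small loops at $x$. Apply Lemma \ref{shorten} to this chain.
\end{proof}

\begin{definition}
A \emph{field of loops of size $\rho$} assigns to each $x\in M$ a loop $f_x\in\Omega_x^\rho$, so that the following holds for some $\eta>0$. If $\operatorname{dist}(x,y)\le\eta$, then $f_y$ moved to $x$ is homotopic in $B(x,\rho)$ to $f_x$ or to $f_x^{-1}$. No continuity is required.
\end{definition}

\begin{proposition}\label{field}
There is a universal $C_3$ with the following property. If $f$ is a field of loops of size $\rho$ on $M\in\cM$ and $C_3\rho\le\min(1,\diam M)$, then each $f_x$ is null-homotopic in $B(x,C_3\rho)$.
\end{proposition}

\begin{proof}
Fix $x_0$. Take a very fine triangulation of $M$ with a 3-simplex $\tau_0$ that has $x_0$ as a vertex. Let $\Lambda^s$ be the space of loops of length $\le s$, and let $\Lambda_\tau^s$ consist of those based in a closed simplex $\tau$. For $s\ge\rho$, moving base points to a vertex $x$ of $\tau$ deforms $\Lambda_\tau^s$ into $\Omega_x^{3s}$ within $\Lambda_\tau^{3s}$. This deformation commutes with reversal.

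We construct reversal-invariant rational chains $c(\tau)$ in $\Lambda_\tau^{C\rho}$ with $\partial c(\tau)=c(\partial\tau)$. For a vertex put $c(x)=\frac12([f_x]+[f_x^{-1}])$. If $\tau$ is an edge, $c(\partial\tau)$ bounds by the definition of a field and Theorem \ref{contraction}. If $\tau$ has dimension $2$ or $3$, the invariant cycle $c(\partial\tau)$ bounds by Lemma \ref{vanishing}. At each stage we increase $C$ and average the filling with its reverse. Summing over the oriented 3-simplices gives a 3-cycle $c$ in $\Lambda^s$, with $s=C\rho\le1$.

Let $O\subset\Lambda^s_{\tau_0}$ be the set of loops that are nontrivial in $B(x_0,2s)$. It is open and closed in $\Lambda^s_{\tau_0}$. So there is a continuous map $p:\Lambda^s\to\tau_0/\partial\tau_0$ that sends a loop in $O$ to its base point and all other loops to the point $\partial\tau_0$. It is constant on constant loops. By (H), $p_*[c]=0$.

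Suppose that $f_{x_0}\in O$. Then $f_x^{\pm1}\in O$ for all vertices $x$ of $\tau_0$. For each face $\tau$ of $\tau_0$, take the part of $c(\tau)$ lying in $O$ and push it to $\tau$ by the base point map. This is a chain map that fixes vertices and is carried by the faces. It therefore sends $\tau_0$ to the generator of $H_3(\tau_0,\partial\tau_0)$. The other 3-simplices contribute nothing to $p_*[c]$. So $p_*[c]\ne0$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{local} and Corollary \ref{cor}}\label{proofs}

Suppose that Theorem \ref{local} is false, and let $M_i$ be the sequence of Lemma \ref{reduction}. There are two possibilities.

\medskip
\noindent\textbf{Case A.} For each $\de>0$ there is $\eta>0$ such that, for most $i$ and all $x\in M_i$, the map $\pi_1B(x,\eta)\to\pi_1B(x,\de)$ is trivial.

\medskip
\noindent\textbf{Case B.} There are $\de_0\in(0,1/4)$ and tiny loops $\alpha_i$ at points $p_i$ that are nontrivial in $B(p_i,\de_0)$.

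\subsection{Case A.}
We adapt the filling argument of \cite{Gr83, NR04}. Fix $R$ so small that Lemma \ref{shorten} produces loops of length at most $1$. Let $\eta<R$ correspond to $\de=R$, and let $\eta'<\eta/10$ correspond to $\de=\eta/10$. For most $i$, the fundamental cycle of a fine triangulation of $M=M_i$ bounds a signed sum of 4-simplices of the Rips complex at scale $\eta'/2$. Map the edges of these simplices to minimizing geodesics, and the 2-faces to discs in balls of radius $\eta/10$. For simplices of the triangulation use their inclusions in $M$.

The 3-faces cancel in pairs, apart from those forming the fundamental cycle. For each 4-simplex take its boundary 3-sphere, remove an open ball from each paired face, and retract the rest of that face to its boundary. Glue the resulting punctured spheres according to the pairing. We get a closed oriented 3-manifold $M'$ and a map $M'\to M$ of degree one. The image of each punctured sphere has diameter less than $\eta$, so all loops in it are $R$-small.

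Let $S^1$ act on $S^3\subset\mathbb C\times\R^2$ by rotating the first factor. We may take the removed balls to be round and centered on the fixed circle. After an isotopy, the gluing maps are equivariant and preserve the slice $\R_{\ge0}\times\R^2$. So $S^1$ acts on $M'$, preserving each piece. The slices form a compact oriented surface $F$ that meets each orbit once, and $\partial F$ is the fixed set. Assign to each point of $F$ its orbit, and to each point of a second copy of $F$ its reversed orbit. This is a family of loops over the double $DF$, and the map $DF\times S^1\to M'\to M$ has degree $\pm2$. By Lemma \ref{shorten} and (H), this map is homotopic to one that factors through $DF$. This is a contradiction.

\subsection{Case B: thin points and chains.}
Here $\diam M_i\ge\de_0$, since $\alpha_i$ is contractible in $M_i$. So all limits have dimension $1$ or $2$. Fix $\la>0$ with $\la/\de_0$ smaller than a suitable universal constant. For most $i$ we will construct a field of loops of size $C\la$ on $M=M_i$ such that some $f_x$ is nontrivial in $B(x,\de_0/5)$. This contradicts Proposition \ref{field}. All statements below hold for most $i$.

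Let $w(x)$ be the pointed Gromov--Hausdorff distance from $B(x,100\la)$ to the set of balls of radius $100\la$ in $[0,\infty)$. Then $w(x_i)\to0$ if and only if the limit of $(M_i,x_i)$ is one-dimensional. Call $x$ \emph{thin} if $w(x)\le\sigma$, and for such $x$ let $t:B(x,100\la)\to[0,\infty)$ be a corresponding approximation. By Proposition \ref{necks} and (D), we can choose $\sigma\ll\la$ so that every thin point $x$ has the following properties.

\begin{itemize}
\item There is a submanifold $W_x$ with $B(x,50\la)\subset W_x\subset B(x,60\la)$. Either it is $S^2\times[0,1]$ or a ball, and we call $x$ \emph{spherical}, or it is $T^2\times[0,1]$ or a solid torus, and we call $x$ \emph{toral}.
\item Each $y\in B(x,40\la)$ with $t(y)\ge\la/2$ has a \emph{cross-section}. This is a sphere, respectively a torus, in $B(y,\la/100)$ that separates $\{t<t(y)-\la/50\}$ from $\{t>t(y)+\la/50\}$ in $W_x$.
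\item If $x$ is toral, $W_x\cap\{t\ge\la/4\}$ lies in a region $P_x\cong T^2\times[0,1]$ whose boundary tori are separated by every cross-section. Either $P_x=W_x$, or $P_x$ is a boundary collar of the solid torus $W_x$.
\end{itemize}

A torus separating the ends of $T^2\times[0,1]$ is parallel to them, and no sphere separates them. So disjoint cross-sections in $P_x$ cobound a product, and no spherical point lies within $10\la$ of a toral point. If the limit at $p_i$ is two-dimensional, we also choose $\sigma$, using (D), so that $B(p_i,20\la)$ contains no thin point.

Next we choose $\kappa<\la/100$ and then $\sigma'<\sigma$ so that the following hold. Here $Z$ is the set of toral points with $w\le\sigma'$.

\begin{itemize}
\item[(P1)] If $y$ is not thin, any two loops of length $\le\kappa$ meeting $B(y,\la/100)$ are linearly dependent in $H_1(B(y,\la/2);\Q)$.
\item[(P2)] If $x\in Z$, every $y\in B(x,10\la)$ is thin. If also $t(y)\ge\la/2$, there are two loops of length $\le\kappa/2$ at $y$ that are independent in $H_1(P_x)$.
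\end{itemize}

Both follow from (D). For (P1) the limits are two-dimensional, and Lemma \ref{normal}(a) applies with $\de=\la/4$. For (P2) the limits are one-dimensional, and a section at $\lim y_i$ is an incompressible torus lying in a ball of radius $o(1)$.

A \emph{chain} is a region $P\cong T^2\times[0,1]$ divided into pieces by parallel tori $T_0,\dots,T_m$, listed from left to right, with $\partial P=T_0\cup T_m$. It may have a solid torus, called a \emph{cap}, attached at either end as a further piece. All pieces must have diameter $\le10\la$. A class $a\in H_1(P)$ is \emph{short at $x$} if some loop at $x$ of length $\le C\la$ in the chain represents $a$ in the union of the pieces it meets. Such unions have abelian fundamental group. So if $a$ is short at all points of a set, these loops satisfy the condition for a field of size $C\la$ on that set.

Let a loop of length $\le100\la$ in $P$ be nonzero in $H_1(P)$. The contraction given by (H) must reach $T_0$ or $T_m$. According to which it reaches first, we say that the loop \emph{exits} to the left or to the right. On the way it meets all the intermediate tori, keeping its class and its length bound. So its class is short at all points on that side of its initial position.

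\begin{lemma}\label{twocaps}
If $M$ is a chain with two caps, the required field exists.
\end{lemma}

\begin{proof}
On a shortest path from $T_0$ to $T_m$ mark points $y_1,\dots,y_n$ at intervals $\le\la$, the first and last at distance $20\la$ from the ends. The ball $B(y_l,20\la)$ lies in $P$ and contains one of the tori. So there is a loop at $y_l$ of length $\le40\la$ with class $a_l\ne0$.

Each $a_l$ is short on one side of $y_l$. For trivial reasons, $a_1$ is short on the left and $a_n$ on the right. So for some $l$, the class $a_l$ is short on the left and $a_{l+1}$ on the right. The class $a_l+a_{l+1}$ is zero or is short on one side, say the left. Then $a_{l+1}=(a_l+a_{l+1})-a_l$ is short everywhere, and defines a field. At the midpoint $x$ of the path we have $B(x,\de_0/5)\subset P$, so $f_x$ is nontrivial in this ball.
\end{proof}

From now on we assume that $M$ is not a chain with two caps.

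\subsection{Case B: construction of the field.}

\textbf{Step 1. Loops at points with $w>\sigma'$.}
Limits at such points are two-dimensional. By (R5) and (D), there is a finite set of radii $r\le\theta\la$ with the following property. For each $x$ with $w(x)>\sigma'$ there are $z\in B(x,\la/100)$ and $r$ in this set such that $B(z,r/\theta)$ is $\theta r/2$-close to a Euclidean disc. Along any sequence, the balls $B(z,r)$ converge to a flat ball. Let $v$ be a shortest loop representing the fiber, and let $g_x$ be $v^k$ moved to $x$. By Lemma \ref{flat}, Proposition \ref{consistent} and (D), the loop $v^k$ has length $\le\kappa/2$, and
\begin{equation}\label{g}
g_y\text{ moved to }x\text{ is homotopic to }g_x^{\pm1}\text{ in }B(x,C\la)
\end{equation}
whenever both are defined and $\operatorname{dist}(x,y)\le\la$.

We claim that if $y$ is toral, $t(y)\ge0.9\la$ and $w(y)>\sigma'$, then
\begin{equation}\label{nonzero}
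g_y\ne0\quad\text{in }H_1(P_y).
\end{equation}
Let $T$ be a cross-section at $y$, and let $\xi_1,\xi_2$ be 1-cocycles on $P_y$ with $(\xi_1\cup\xi_2)[T]=1$. Let $\eta<\la/100$, and suppose that all loops of length $\le\eta$ meeting the $\eta$-neighborhood of $T$ are null-homologous in $P_y$. Evaluated on minimizing geodesics, $\xi_1$ and $\xi_2$ define cocycles on the Rips complex of this neighborhood at scale $\eta/3$. Let $\xi_0$ be the coboundary of the characteristic function of one side of $T$. Then $\xi_0\cup\xi_1\cup\xi_2$ extends by zero to a cocycle on the Rips complex of $M$, with value $\pm1$ on $[M]$. So $\FillRad(M)\ge\eta/6$.

Since $\FillRad(M_i)\to0$, there are therefore tiny loops within $o(1)$ of $T$ that are nonzero in $H_1(P_y)$. Now Lemma \ref{normal}(a) with $\de=\la/4$, together with (D), gives \eqref{nonzero}.

\medskip
\textbf{Step 2. Each point of $Z$ lies in a solid torus along which the fiber stays short.}
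Let $x\in Z$. Start at a point of $B(x,2\la)$ with $t\ge\la$, which is thin by (P2). Walk along the approximating intervals in both directions, in steps of length $\la$, and choose a cross-section at each point reached. In each direction, stop at the first point that is not thin, or at the first thin point with the end of the interval less than $3\la$ ahead. In the first case we call the end \emph{open}. In the second case the last cross-section bounds a cap. The walk cannot close up, because $M$ is not a torus bundle. We obtain a chain $P$ with cross-sections $T_0,\dots,T_m$ at points $y_0,\dots,y_m$.

Two loops of length $\le\kappa$ that are independent in $H_1(P)$ cannot exit through the same open end. This follows from (P1), because the $\la/2$-ball at that end lies in the product region of the preceding thin point. By (P2) there are independent loops $a,b$ of length $\le\kappa/2$ at the starting point. If both ends were open, two of the loops $a$, $b$, $ab$ would exit through the same one. So the chain has a cap, and by our assumption exactly one. Say that it is attached to $T_m$.

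Let $j$ be the least index for which $B(y_j,5\la)$ meets $Z$. By (P2), $y_j$ is toral and $j\ge1$. Hence $B(y_j,3\la)\subset B(y_{j-1},5\la)$ does not meet $Z$, and so $w>\sigma'$ on $B(y_j,3\la)$. Let $E$ be the solid torus to the right of $T_j$. It contains $B(x,2\la)$.

Let $a_E\in H_1(P)$ be the class of $g_{y_j}$, which is nonzero by \eqref{nonzero}. We claim that $a_E$ is short on $E$. This is clear if $j=m$. Otherwise, $a_E$ is represented by the loop $a=v^k$, of length $\le\kappa/2$, at a point $z\in B(y_j,\la/100)$. By (P2) there is a loop $b$ at $z$ of length $\le\kappa/2$ that is independent of $a$. At most one of $a$, $b$, $ab$ exits through the open end, so two of them exit to the right. The class $a_E$ is the class of one of these two, or their difference. This proves the claim.

\medskip
\textbf{Step 3. The field.}
Choose a minimal finite family of these solid tori covering $Z$. Its members are disjoint. Indeed, suppose that $E$ and $E'$ meet. After exchanging them if necessary, $\partial E$ meets $E'$, so $\partial E$ is a cross-section of the chain containing $E'$. If $E$ lies on the side of $\partial E$ facing the cap of $E'$, then $E\setminus E'$ is within distance $\la$ of $\partial E'$. It contains no point of $Z$, contrary to minimality. If $E$ lies on the other side, then after discarding superfluous tori we see that $M$ is a chain with two caps.

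On each member $E$ of the family, let $f_x$ be a loop showing that $a_E$ is short at $x$. Outside these solid tori, let $f_x=g_x$ if $w(x)>\sigma'$. The remaining points are spherical, and there we let $f_x$ be constant.

This is a field of size $C\la$. Inside each $E$ the condition holds as noted above. Between points where $f=g$ it is \eqref{g}. Across $\partial E$ it follows from \eqref{g} as well, since $g_{y_j}$ represents $a_E$. Near a spherical point $x$, all the loops involved lie in the simply connected set $W_x$.

It remains to find a nontrivial loop of the field. Let $X$ be the limit at $p_i$. Suppose that $\dim X=2$. Every point of the solid tori is within $10\la$ of a thin point, so $f_{p_i}=g_{p_i}$ by the choice of $\sigma$. By Lemma \ref{normal}(a), a positive power of $\alpha_i$ is a power of the fiber. Since $\pi_1B(p_i,\de_0)$ is torsion-free, $f_{p_i}$ is nontrivial in it.

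Suppose that $\dim X=1$. The sections are tori, because $\alpha_i$ is nontrivial. So all points at bounded distance from $p_i$ belong to $Z$, and they lie in a single $E$. Choose a segment of length $\de_0/2$ in the interior of $X$, and let $x_i$ converge to its midpoint. By Proposition \ref{necks}, $B(x_i,\de_0/5)$ lies in a copy of $T^2\times[0,1]$, in which the nearby tori of the chain are incompressible. Since $a_E\ne0$, the loop $f_{x_i}$ is nontrivial in this ball.

This completes Case B and the proof of Theorem \ref{local}. \qed

\subsection{Nonnegative Ricci curvature.}
Theorem \ref{main} is Theorem \ref{local} with $r=(\Vol(M)/\eps)^{1/3}$.

To prove Corollary \ref{cor}, let $r=\ell(M)/2$ and $D=\diam M$. By Theorem \ref{local} there is $x$ with $\Vol B(x,r)>\eps r^3$. We claim that $\Vol B(x,r)\le12r\Vol(M)/D$. This is trivial if $D\le12r$. Otherwise choose $y$ at distance $s\ge D/2$ from $x$. The ball $B(x,r)$ lies in $B(y,s+r)\setminus B(y,s-r)$, so the Bishop--Gromov inequality gives
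$$\Vol B(x,r)\le\Big(1-\Big(\frac{s-r}{s+r}\Big)^3\Big)\Vol(M)\le\frac{6r}{s}\Vol(M).$$
Hence $\ell(M)^2D\le48\eps^{-1}\Vol(M)$. For a closed minimal surface $\Sigma$, the Heintze--Karcher inequality \cite{HK} gives $\Vol(M)\le2D\Area(\Sigma)$, and the second estimate follows. \qed

\section{Further discussion}\label{further}

Our proof uses compactness and gives no numerical value for the constant in Theorem \ref{main}. It would be interesting to find an explicit one.

We do not settle Gromov's conjecture for arbitrary metrics on $S^3$. Without a curvature bound the local fundamental groups need not be virtually nilpotent, and we have no substitute for Theorem \ref{contraction}.

One may also ask whether Theorem \ref{main} holds in higher dimensions, even for nonnegative sectional curvature. Two steps of our argument depend on the dimension in a serious way. Local fundamental groups of rank two occur only over one-dimensional limits, where a loop has just two directions in which to escape. Also, the local covers have $\pi_2$ of rank at most one, so that averaging over reversal removes every obstruction to building the cycle.

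\end{document}
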